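\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{\bf Uniqueness of Long Stokes Waves of Prescribed Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether a Stokes wave on water of finite depth is determined by its depth, wavelength and height. We prove that it is, at all heights below that of the limiting wave, as soon as the ratio of wavelength to depth exceeds an absolute constant. In particular the limiting wave is then the highest one. The proof continues the Bernoulli condition analytically into the fluid and uses the resulting function as a weight in energy inequalities for the linearized problem. The constant is not explicit, and shorter waves are not covered.
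\end{abstract}

\section{Introduction}

A Stokes wave is a steady, periodic, irrotational gravity wave over a flat bed whose profile is a symmetric graph with one crest and one trough per period. It is customary to specify such a wave by three lengths: the wavelength $L$, the height $H$ from trough to crest, and the mean depth $d$. As in \cite{AT}, we take $d$ to be the flux divided by the mean velocity $c$ along the bed, both measured in the frame of the wave. This is also called the conformal mean depth. The speed $c$ is unknown.

Existence is well understood. Small waves were constructed by Struik \cite{St}. Keady and Norbury \cite{KN} and Amick and Toland \cite{AT} showed that, for any $d$ and $L$, there is a connected set of Stokes waves which starts at the flat surface and along which the fluid speed at the crest tends to zero. The limiting wave has a corner at its crest \cite{AFT} and is traditionally called the wave of greatest height.

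Computations \cite{Co} indicate that $H$ increases along this set, so that the three lengths determine the wave, but this has remained unproved. Local bifurcation gives uniqueness below a height which depends on $L/d$, and near-critical waves, which are small, are described in \cite{KK}. Garabedian \cite{Ga} proposed a variational approach to uniqueness. In infinite depth, Kobayashi \cite{Ko} gave a computer-assisted proof of uniqueness for a bounded range of Nekrasov's parameter, and waves close to the limiting one were recently parametrized by their steepness in \cite[Proposition 3.5]{X}. The related question for solitary waves appears in the survey \cite{H}. We know of no finite value of $L/d$ for which all heights have been covered.

The purpose of this paper is to settle the problem for long waves.

\begin{theorem}\label{main}
There is an absolute constant $\ell_0$ such that the following holds whenever $L\ge 2\ell_0d$, for some $H_*\in(0,2d]$ depending on $d$ and $L$.
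\begin{enumerate}
\item For $0<H<H_*$ there is exactly one Stokes wave of mean depth $d$, wavelength $L$ and height $H$, up to translation and reversal of the flow. For $H\ge H_*$ there is none.
\item Along a sequence of these waves, the speed at the crest tends to $0$ if and only if $H\to H_*$.
\end{enumerate}
\end{theorem}

The constant $\ell_0$ comes from a compactness argument, and we do not prove anything about uniqueness when $L<2\ell_0d$.

To see the difficulty, let $q_0$ and $q_1$ be the fluid speeds at the crest and at the trough. Bernoulli's law gives
\[
H=\frac{q_1^2-q_0^2}{2g}.
\]
As $q_0\to0$, the wave speed and the other global quantities oscillate. This was found asymptotically by Longuet-Higgins and Fox \cite{LF}, and Plotnikov \cite{Pl} proved that the speed does not determine a solitary wave. One therefore has to show that these oscillations never overcome the variation of $q_0^2$, which is itself small. This calls for a rate of decay of linearized solutions away from the crest, with good constants.

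We obtain such a rate from the holomorphic extension $\rho$ of the squared surface speed. The continuation of water waves by a complex differential equation goes back to Lewy \cite{Le}, and was used globally by Plotnikov and Toland \cite{PT} in their work on convexity. Here we show that $\rho$ takes its values in a quadrant. This provides weights for energy inequalities, which are related to the monotonicity formulas for the half-Laplacian in \cite{CS,FL}. It also gives a lower bound for the speed of long waves, complementing the upper bound of \cite{KP}.

The paper is organized as follows. Section 2 sets up the problem and describes the limits of long waves. Section 3 constructs $\rho$, and Section 4 deduces the bound for the speed. Section 5 contains the energy inequalities, which are applied in Section 6 to waves whose height is bounded below. Section 7 treats small heights, and Section 8 completes the proof.

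\section{Stokes Waves and Their Long Wave Limits}

We choose units in which $d=c=1$. Then $g$ stands for the unknown number $gd/c^2$, and the wavelength is $2\ell$. We always assume $\ell\ge4$.

A Stokes wave is described by the position $z=x+iy$ as a function of the complex potential $\zeta=\phi+i\psi$. The function $z$ is holomorphic near the strip $0\le\psi\le1$ (this is no restriction, by \cite{Le}), is real for $\psi=0$, and satisfies
\[
z(-\bar\zeta)=-\overline{z(\zeta)},\qquad z(\zeta+2\ell)=z(\zeta)+2\ell .
\]
The complex velocity $W=1/z'=e^{\tau+i\theta}$ has $|\theta|<\pi/2$. On $\psi=1$, the quantity $|W|^2+2gy$ is constant, and $y$ is decreasing and not constant for $0\le\phi\le\ell$.

Let $R=(0,\ell)\times(0,1)$. We call its sides the top, the bottom, the crest line ($\phi=0$) and the trough line ($\phi=\ell$), and write $\Gamma$ for the union of the last three. On the top we set $\rho=|W|^2$, and a prime denotes $d/d\phi$. Bernoulli's law is equivalent to
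\begin{equation}\label{nek}
(|W|^3)'=3g\sin\theta\quad\text{on the top.}
\end{equation}
By \eqref{nek} and the Cauchy--Riemann equations, the two quantities
\begin{equation}\label{inv}
\Re\int_0^1\frac{d\psi}{W}+\frac{\rho}{2g},\qquad \Re\int_0^1W\,d\psi-\frac{\rho^2}{4g}
\end{equation}
do not depend on $\phi$. This expresses the conservation of the head and of the flow force \cite{BL}. The following facts are essentially classical.

\begin{lemma}\label{basic}
\begin{enumerate}
\item We have $\theta>0$ and $\theta_\psi\ge0$ in $R$ and on the open top. Along $\Gamma$, $W$ is real and increases strictly from $q_0=W(i)<1$ to $q_1=W(\ell+i)>1$.
\item The horizontal velocity $|W|\cos\theta$ is nondecreasing along the top.
\item If $I\subset[0,\ell]$ is an interval of length $s$, then $\inf_I\tau'/\theta\le(\pi/s)\coth(\pi/s)$. Moreover
\begin{equation}\label{crude}
g>q_0^3,\qquad Hq_1<2,\qquad q_1^3/8\le g\le2q_1^3 .
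\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
1. The harmonic function $\theta$ vanishes on $\Gamma$ and is nonnegative on the top. A zero on the open top would give $\theta_\psi=\tau'=0$, against Hopf's lemma. The function $\theta_\psi$ is harmonic, even in $\psi$, zero on the vertical sides and nonnegative on the top. Hopf's lemma on $\Gamma$ gives the monotonicity of $W$, and the mean of $1/W$ on the bottom is $1$.

2. The pressure $P=\mathrm{const}-|W|^2/2-gy$ is superharmonic, vanishes on the surface and has $P_y=-g$ on the bed. Hence $P\ge0$, so that $P_y\le0$ on the surface and $P_x\le0$ on its descending part. By Euler's equation the horizontal acceleration there is $-P_x\ge0$.

3. Let $I=[\phi_0,\phi_0+s]$ and $k=\pi/s$. Green's formula for $\theta$ and $\sin k(\phi-\phi_0)\sinh k\psi$ gives
\[
\int_I(\tau'-k\coth k\;\theta)\sin k(\phi-\phi_0)\,d\phi\le0,
\]
with equality for $I=[0,\ell]$. Since $\tau'=g|W|^{-3}\sin\theta$, the equality yields $q_0^3<g\le2q_1^3$. The second quantity in \eqref{inv} gives $H(q_0^2+q_1^2)/2<q_1$. Thus $Hq_1<2$ and $g>q_1(q_1^2-q_0^2)/4$. This implies $g\ge q_1^3/8$ if $q_0\le q_1/2$, and otherwise $g>q_0^3$ does.
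\end{proof}

Convergence to solitary waves was proved in \cite{AT} for a fixed value of Nekrasov's parameter. We need a version which is uniform up to the limiting wave.

\begin{proposition}[Long wave limit]\label{limit}
Every sequence of Stokes waves with $\ell_n\to\infty$ has a subsequence along which
\[
g_n\to g\in[\tfrac18,1],\qquad q_{0,n}\to q,\qquad q_{1,n}\to1,\qquad H_n\to\alpha=\frac{1-q^2}{2g},
\]
and for which the following hold.
\begin{enumerate}
\item Outside any fixed neighbourhood of $i$, and everywhere if $q>0$, the functions $\log W_n$ and all their derivatives are uniformly bounded and converge locally uniformly. Moreover $\limsup_n\sup_{T\le\phi\le\ell_n}|W_n-1|\to0$ as $T\to\infty$.
\item If $W=\lim W_n$ and $u(\psi)=W(i\psi)$, then $u(\psi)\to q$ as $\psi\to1$, and
\begin{equation}\label{mom}
\int_0^1\frac{d\psi}{u}=1+\alpha,\qquad\int_0^1u\,d\psi=1-\alpha+g\alpha^2 .
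\end{equation}
\item If $\alpha>0$, then for every $T$ there is $c_T>0$ such that $\rho_n\rho_n'\ge c_T\phi^{4/3}$ on $[0,T]$ for large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Put $V_n=W_n/q_{1,n}$. It satisfies \eqref{nek} and \eqref{inv} with $g_n$ replaced by $\gamma_n=g_n/q_{1,n}^3\in[\frac18,2]$. Lemma \ref{basic} with $I=[0,s]$ gives $c\min(\phi,1)\le|V_n|^3\le1$ on the top. So $\theta_n$ is a bounded harmonic function whose normal derivative on the top is bounded away from the crest. Reflection in $\Gamma$, Schauder estimates and \eqref{nek} then bound all derivatives of $\log V_n$ away from the crest, and everywhere if $V_n(i)$ is bounded below. Pass to limits $V$ and $\gamma$.

Since $\int\sin\theta_n\,d\phi\le8/3$, the function $V$ tends to a constant $v\in(0,1]$ as $\phi\to\infty$. Lemma \ref{basic}, applied on long intervals far from the crest, gives $\gamma\le v^3$. Let $t=v(1-v^2)/2\gamma$. By \eqref{inv}, the integrals of $1/V_n$ and $V_n$ over the trough line tend to $(1-t)/v$ and $v(1+t+\gamma t^2/v^3)$. Their product is at least $1$, so $1\le(1-t)(1+t+t^2)=1-t^3$. Hence $t=0$ and $v=1$.

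As $|V_n|$ increases along the top, both $1-|V_n|$ and $\int\sin\theta_n$ are uniformly small beyond $\phi=T$ for large $T$. With the bounds on derivatives, so is $V_n-1$. Finally $q_{1,n}$ is the mean of $1/V_n$ on the bottom, so it tends to $1$.

2. The functions $|W_n|^3$ are uniformly Lipschitz on the top. Hence the harmonic functions $y_n$ converge uniformly near the crest, and the maximum principle for $\log|W_n|$ gives $u\to q$ also when $q=0$. Now compare the values of \eqref{inv} on the crest line and on the trough line, and pass to the limit.

3. The limit $\theta$ is not zero. Hopf's lemma and $\theta_\psi\ge0$ give $\theta_n(\phi+i)\ge\theta_n(\phi+i/2)\ge c_T\phi$, and $\rho\rho'=2g|W|\sin\theta$.
\end{proof}

\section{Analytic Continuation of the Bernoulli Condition}

In this section we fix a Stokes wave of any wavelength and regard $W$ as a function on the half cell $\Omega=z(R)$. On the surface $d\bar z/dz=W^2/\rho$ and $d\rho=ig(dz-d\bar z)$. Hence $\rho$ has a holomorphic extension near the surface, which satisfies
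\begin{equation}\label{ode}
\frac{d\rho}{dz}=ig\Big(1-\frac{W^2}{\rho}\Big).
\end{equation}

\begin{theorem}[Continuation]\label{cont}
\begin{enumerate}
\item The function $\rho$ extends to a bounded holomorphic function on $\Omega$. It is continuous up to the bed for $0<x<\ell$, and $-\pi/2<\arg\rho<0$ below the surface.
\item The function $W^2$ extends holomorphically to $0<\phi<\ell$, $0<\psi<2$, with positive imaginary part.
\item Let $\kappa=0$ or $\kappa=18/25$, and $\omega_\kappa=\frac12\rho^\kappa(\rho+W^2)$. Along some sequence of vertical segments $x=x_k\to0$, $\omega_\kappa$ converges uniformly to a function with nonnegative real part. For $\kappa=0$ this real part is at least $W^2/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Solve \eqref{ode} along the vertical line $z=z_0-it$ issuing from a point $z_0$ of the surface with $0<x<\ell$. Writing $\rho=A-iB$, we have
\begin{equation}\label{vert}
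\frac{d\rho^2}{dt}=2g(\rho-W^2),\qquad\frac{d(AB)}{dt}=g(B+\Im W^2).
\end{equation}
The first equation bounds $\rho$. Since $\Im W^2>0$ above the bed, the second shows that $AB$ becomes positive and keeps increasing. So the solution stays in the open quadrant and reaches the bed. It is real analytic in $(x,y)$ and holomorphic near the surface, hence holomorphic in $\Omega$.

2. Define $W$ at $\bar\zeta+2i$ as the complex conjugate of $\rho/W$ at $\zeta$. This agrees with $W$ on the top. Its argument $\theta-\arg\rho$ is a bounded positive harmonic function on $R$, whose upper limits at the boundary are at most $\pi/2$. It is therefore less than $\pi/2$.

3. By \eqref{vert} and Ascoli's theorem, $\rho$ converges uniformly along some sequence of segments. The limit $A-iB$ has $A,B\ge0$ and satisfies \eqref{vert} with $W$ real and increasing in $t$, and $B(0)=0$. This settles the case $\kappa=0$.

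Where $B>0$, we have $dB/dt=gW^2B/(A^2+B^2)$, and so
\[
\frac{d(B^3)}{dt}\le3gW^2B=3W^2\,\frac{d(AB)}{dt}.
\]
Integrating from the last zero of $B$ gives $B^2\le3AW^2$. With $s=B/W^2$ we thus have $A/W^2\ge s^2/3$, and
\[
-\arg\omega_\kappa\le\frac{\kappa\pi}{2}+\beta_1(s)-\kappa\beta_2(s),\qquad\beta_1=\arctan\frac{3s}{3+s^2},\quad\beta_2=\arctan\frac s3 .
\]
The derivative of $\beta_1-\frac45\beta_2$ has the sign of $(1-s^2)(11+s^2)$. Its maximum is therefore $\arctan\frac34-\frac45\arctan\frac13=\frac65\arctan\frac13<\frac25$. Also $\beta_1\le\pi/4$. Hence
\[
\beta_1-\tfrac{18}{25}\beta_2=\tfrac9{10}\big(\beta_1-\tfrac45\beta_2\big)+\tfrac1{10}\beta_1<\tfrac9{25}+\tfrac\pi{40}<\tfrac7{25}\cdot\tfrac\pi2 ,
\]
and $|\arg\omega_\kappa|\le\pi/2$.
\end{proof}

\section{A Lower Bound for the Speed}

We now consider a limit as in Proposition \ref{limit}, with $\alpha>0$, and bound $g$ from above in terms of $q$. Put
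\[
D=1+\alpha,\qquad\varepsilon=gD-1,\qquad\text{so that}\qquad g=\frac{1+q^2}2+\varepsilon .
\]
By \eqref{mom},
\begin{equation}\label{var}
\int_0^1(1-Du)^2\,\frac{d\psi}{u}=D\alpha^2\varepsilon .
\end{equation}
Hence $\varepsilon>0$, which is the bound of \cite{KP}. Since $2g\alpha\le1$, it follows that $D<2$.

\begin{theorem}[Speed bound]\label{speed}
We have
\begin{equation}\label{eps}
\varepsilon\le\frac{(1-q)^2(3+q^2)}{4(1+8q+3q^2)} .
\end{equation}
Moreover $g<1-q$ for $q\le0.1$, $g\le0.95-q$ for $0.1\le q\le0.3$, and $\varepsilon\le0.211(1-q)^2$ for $q\ge0.3$. In particular $g<1$.
\end{theorem}

\begin{proof}
By Theorem \ref{cont} and normality, $W^2$ extends to the half-strip $\phi>0$, $0<\psi<2$ with positive imaginary part. The map $t=\cosh(\pi\zeta/2)$ sends this half-strip onto the upper half-plane. It sends the bottom and the crest line, where $0<W<1$, onto $(0,\infty)$. Thus $\Phi=1/(1-W^2)$ is a Pick function of $t$ which is real and analytic on $(0,\infty)$. By the Nevanlinna representation \cite{Do}, it is increasing and concave there. On the crest line $t=\cos(\pi\psi/2)$, so $\Phi=1/(1-u^2)$ is a decreasing concave function of $\psi$.

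Give $(0,1)$ the probability measure proportional to $(1-u^2)\,d\psi/u$, and let
\[
\xi=\log\frac{1+u}{1-u}-\log\frac{1+q}{1-q}\ \ge0 .
\]
Since $(1-u^2)|d\psi|/u=|d\xi|/|\Phi_\psi|$, the variable $\xi$ has a nondecreasing density on some interval $[0,\xi_1]$. From \eqref{mom},
\[
P:=\E e^{-\xi}=\frac{(1+q)^2}{3+q^2},\qquad
P\,\E e^{\xi}=\frac{16g+(1-q^2)^2}{(3+q^2)^2}=1+\frac{16\varepsilon}{(3+q^2)^2}.
\]

Define $r>0$ by $(1-e^{-r})/r=P$, and let $Q=(e^r-1)/r$. We claim that $\E e^\xi\le Q$, by the usual sign change argument \cite{KaN}. Indeed $P\le(1-e^{-\xi_1})/\xi_1$, so $\xi_1\le r$. The density of $\xi$ minus the uniform density on $[0,r]$ therefore has the signs $-,+,-$, and it is orthogonal to $1$ and $e^{-\xi}$. A suitable function $e^\xi-c_1-c_2e^{-\xi}$ has the opposite signs, and the claim follows.

Comparing power series gives
\[
4PQ=\frac{8(\cosh r-1)}{r^2}\le\frac{2\sinh r}{r}+2=P+Q+2 .
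\]
As $P\ge1/3$, this means $PQ-1\le(1-P)^2/(4P-1)$, which yields \eqref{eps}.

The ratio $(3+q^2)/(1+8q+3q^2)$ decreases on $[0,1]$ and is less than $0.844$ at $q=0.3$. This gives the bound for $q\ge0.3$. For $0.1\le q\le0.3$, the bound follows from \eqref{eps} and
\[
-1.2+16.4q-32.6q^2-26q^3-7q^4\ge0,
\]
which holds because this polynomial is concave and positive at both endpoints.

Finally let $q\le0.1$ and suppose that $g\ge1-q$. Then $e^r=Q/P\ge(17-16q-2q^2)/(1+q)^4$, so $r\ge2.83-5.1q$. The function $r/(1-e^{-r})=r+r/(e^r-1)$ is increasing, and its last term is decreasing and exceeds $0.177$ at $2.83$. Hence $1/P>3-5.1q$. This contradicts $1/P=3-2q(3+q)/(1+q)^2\le3-5.1q$.
\end{proof}

\section{Energy Inequalities for the Linearized Problem}

Let $\K$ be the Fourier multiplier $k\coth k$, and let $\nu=g/q_0^3$. Since $\tau'=\K\theta$ on the top, \eqref{nek} is equivalent to Nekrasov's equation
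\begin{equation}\label{N}
\theta=\K^{-1}\left(\frac{\nu\sin\theta}{1+3\nu\int_0^\phi\sin\theta}\right)
\end{equation}
in the space $X$ of odd $2\ell$-periodic $C^1$ functions. Stokes waves correspond to the solutions with $0<\theta<\pi/2$ on $(0,\ell)$. Indeed $(\theta,\nu)$ determines $V=g^{-1/3}W$, and $g^{1/3}$ is the mean of $1/V$ on the bottom.

Let $(\dot\theta,\dot\nu)$ solve the linearization of \eqref{N} at a Stokes wave, and let $f$ be the corresponding variation of $\log V$. Then $f$ is holomorphic in $R$, smooth up to the boundary and real on $\Gamma$. It satisfies $f(i)=-\dot\nu/3\nu$ and
\begin{equation}\label{lin}
(|W|^3\Re f)'=g\cos\theta\,\Im f\quad\text{on the top.}
\end{equation}
Put $p=\rho\Re f$ on the top, with values $p_0$ at the crest and $p_1$ at the trough. Let $\bar f$ be the mean of $f/W$ on the bottom. Then $\dot g=-3g\bar f$, and the variation of the height is given by
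\begin{equation}\label{dH}
g\dot H=p_1+gH\bar f-p_0 .
\end{equation}
Equation \eqref{lin} can also be written as
\begin{equation}\label{lin2}
g\Im f\,dx=dp+\frac{p}{2\rho}\,d\rho .
\end{equation}
Since $dz=dx-i\,d\rho/2g$ and $W^2dz=\rho\,d\bar z$ on the top, it gives $g\Im(f\,dz)=dp$ and $g\Im(W^2f\,dz)=d(\rho p)$. By Cauchy's theorem, the quantities
\begin{equation}\label{linv}
p-g\Re\int_0^1\frac fW\,d\psi,\qquad\rho p-g\Re\int_0^1Wf\,d\psi
\end{equation}
do not depend on $\phi$.

\begin{theorem}[Energy inequalities]\label{energy}
\begin{enumerate}
\item For $0<s<\ell$,
\begin{equation}\label{E1}
g\int_0^1f(i\psi)^2d\psi\le\frac{p_0^2}{q_0}-\frac{p^2}{|W|\cos\theta}(s+i)+g\Re\int_0^1f(s+i\psi)^2d\psi .
\end{equation}
\item Let $\Sigma$ be the vertical segment $x=\ell/2$ in $\Omega$, and let $\rho_*,p_*$ be the values at its upper end. For $\kappa\in\{0,18/25\}$ and $\lambda\in\R$,
\begin{align}
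q_0^{2\kappa}p_0(p_0+2\lambda q_0^2)\ge{}&\rho_*^\kappa p_*(p_*+2\lambda\rho_*)-g\Re\int_\Sigma(f+\lambda)^2\omega_\kappa\,dy\notag\\
&+\int_{q_0^2}^{\rho_*}\big((1-\kappa)p^2-(1+2\kappa)\lambda\rho p\big)\rho^{\kappa-1}d\rho .\label{E2}
\end{align}
If $\kappa=\lambda=0$, one may add $\frac g2\int_0^1W(i\psi)f(i\psi)^2d\psi$ to the right-hand side.
\end{enumerate}
\end{theorem}

\begin{proof}
1. Take the imaginary part of $\oint f^2d\zeta=0$ around $(0,s)\times(0,1)$. On the top, \eqref{lin} gives $g\Im f^2=m\,(w^2)'$, where $w=|W|^3\Re f$ and $m=1/(|W|^3\cos\theta)$. By Lemma \ref{basic}, $m$ is decreasing, and an integration by parts gives \eqref{E1}.

2. Take the imaginary part of $\oint(f+\lambda)^2\omega_\kappa\,dz=0$ around the part of $\Omega$ where $x_k<x<\ell/2$. On the bed, $f$ is real and $\Im\omega_\kappa<0$. On the left side, Theorem \ref{cont} gives the sign of the integral as $k\to\infty$. Hence
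\[
\Im\int_{\rm top}(f+\lambda)^2\omega_\kappa\,dz\le\Re\int_\Sigma(f+\lambda)^2\omega_\kappa\,dy ,
\]
where the top is oriented to the right. For $\kappa=0$, the left side contributes the stated additional term. On the top $\omega_\kappa\,dz=\rho^{1+\kappa}dx$, and by \eqref{lin2},
\[
g\Im(f+\lambda)^2\rho^{1+\kappa}dx=d\big(\rho^\kappa p(p+2\lambda\rho)\big)+\big((1-\kappa)p^2-(1+2\kappa)\lambda\rho p\big)\rho^{\kappa-1}d\rho .\qedhere
\]
\end{proof}

\section{Waves of Finite Height}

This section shows that the height has no critical point among long waves which are not small.

\begin{theorem}[Nondegeneracy]\label{nondeg}
For every $\delta>0$ there is $\ell(\delta)$ with the following property. At a Stokes wave with $\ell\ge\ell(\delta)$ and $H\ge\delta$, every nonzero solution of the linearized problem has $\dot H\ne0$. If in addition $q_0\le0.1$, then $\dot H\dot\nu>0$.
\end{theorem}

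\begin{proof}
Suppose not. By \eqref{dH} there are waves with $\ell_n\to\infty$ and $H_n\ge\delta$, and solutions $f_n\ne0$, such that one of the following holds for all $n$:
\begin{equation}\label{alt}
p_0=p_1+gH\bar f,\qquad\text{or}\qquad q_0\le0.1\ \text{ and }\ |p_0|\le|p_1+gH\bar f| .
\end{equation}
We omit the index $n$ when no confusion can arise, and pass to subsequences freely. Proposition \ref{limit} applies with $\alpha\ge\delta$, and the limit has $g<1$ by Theorem \ref{speed}.

\emph{Step 1: bounds.} Let $a=\Re f$, extended by reflection to $(0,2\ell)\times(-1,1)$. We normalize $f_n$ by
\begin{equation}\label{norm}
\int_0^1W(i\psi)f(i\psi)^2d\psi+\int_0^1a(\phi+i)^2\rho\rho'\,d\phi+\sup_{1\le s\le\ell}\int_s^{s+1}a(\phi+i)^2d\phi=1 .
\end{equation}
The integral of $1/W$ over the crest line is bounded, and $\rho\rho'\ge c\phi^{4/3}$ on $[0,1]$. So the Cauchy--Schwarz inequality bounds $\int_0^1|f(i\psi)|\,d\psi$ and $\int_0^1\phi|a(\phi+i)|\,d\phi$.

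Represent $a$ by its Poisson integral in the rectangle. The Poisson kernel vanishes to first order at the corners and decays exponentially in the horizontal direction. Thus the data on the vertical sides, and within distance $1/4$ of the corners, contribute a function with bounded derivatives in $\frac12\le\phi\le\ell$. The remaining data are bounded in $L^2$ on unit intervals. Since $\Im f=0$ on the bottom, the conjugate function $\Im f$ is then bounded in $L^2$ on unit intervals of the top in $\phi\ge\frac34$. By \eqref{lin} so is $a'$. Iterating, we find that $f_n$ and its derivatives are uniformly bounded for $1\le\phi\le\ell_n$. The Poisson integral also gives $|f_n|\le C\phi^{-1/2}$ on the bottom for $\phi\le1$.

\emph{Step 2: the far field.} Let $\phi_n\to\infty$ with $\phi_n\le\ell_n$. Any limit $F$ of $f_n(\phi_n+\cdot)$ is bounded in the whole strip and real on the bottom, and $(\Re F)'=g\Im F$ on the top. Hence $(\K-g)\Im F=0$. As $g<1\le k\coth k$, the function $F$ is a real constant. The first quantity in \eqref{linv} is bounded, so we may assume that it converges, and its limit must be $(1-g)F$. Therefore $F=f_\infty$ does not depend on $(\phi_n)$, that is,
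\[
\lim_{T\to\infty}\limsup_n\sup_{T\le\phi\le\ell_n}|f_n-f_\infty|=0 .
\]
In particular $p_1$, $p_*$ and $\bar f$ tend to $f_\infty$. By \eqref{vert} and continuous dependence, $\omega_\kappa\to1$ uniformly on $\Sigma$.

If $f_\infty=0$, then $p_0\to0$ by \eqref{alt}. Inequality \eqref{E2} with $\kappa=\lambda=0$ then shows that the first two terms of \eqref{norm} tend to $0$. With part 3 of Proposition \ref{limit} it shows the same for $\int_1^Ta^2d\phi$, for every $T$. This contradicts \eqref{norm}.

Dividing by $f_\infty$, we may thus assume that $f_\infty=1$. Let $\pi_0=\lim p_0$. By \eqref{alt},
\[
|\pi_0|\le1+g\alpha=\frac{3-q^2}{2},\qquad\text{and}\qquad\pi_0=\frac{3-q^2}2\ \text{ if }q>0.1 .
\]

\emph{Step 3: the case $q\le0.3$.} Take $\kappa=18/25$ in \eqref{E2}. Minimizing the integrand over $p$ bounds the last integral from below, in the limit, by
\[
-\frac{(1+2\kappa)^2\lambda^2}{4(1-\kappa)(2+\kappa)}\ge-2\lambda^2 .
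\]
We obtain
\begin{equation}\label{high}
q^{1.44}\,\pi_0(\pi_0+2\lambda q^2)\ge(1-g)(1+\lambda)^2-3\lambda^2 .
\end{equation}
If $q\le0.1$, take $\lambda=0$. The left-hand side is at most $\frac94q^{1.44}\le q$, while $1-g>q$. This is a contradiction.

If $0.1<q\le0.3$, take $\lambda=1/8$. Then \eqref{high} and Theorem \ref{speed} give
\[
q^{1.44}\Big(\frac94-q^2\Big)\ge\frac{81q+1.05}{64}.
\]
The left-hand side is convex on $[0.1,0.3]$. At the two endpoints it is less than $0.09$ and $0.383$, whereas the right-hand side exceeds $0.14$ and $0.396$. This is again a contradiction.

\emph{Step 4: the case $q>0.3$.} Let $f$ now denote a weak limit in $L^2$ of $f_n$ on the crest line. From \eqref{E1} with $s=\ell_n/2$,
\begin{equation}\label{low}
g^2\int_0^1f^2d\psi\le g\Big(\frac{(3-q^2)^2}{4q}-1+g\Big).
\end{equation}
We show that the right-hand side is less than $9/2$ and that the left-hand side is greater.

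By Theorem \ref{speed}, $g\le\frac12(1+q^2)+0.211(1-q)^2$. This convex function is less than $2/3$ on $[0.3,0.45]$. The function $(3-q^2)^2/4q$ is decreasing, and it is less than $7.06$ at $0.3$ and less than $4.35$ at $0.45$. So the right-hand side of \eqref{low} is less than $\frac23(7.06-\frac13)<\frac92$ if $q\le0.45$, and less than $4.35$ otherwise.

The same bounds give $qD\ge q(7-3q^2)/4>\frac12$ if $q\le0.45$, and $qD\ge q(3-q^2)/2>\frac12$ otherwise. Thus $\frac12<Du<2$, and so $(1+Du)^2/(Du)\le\frac92$. By \eqref{var},
\[
\int_0^1\Big(\frac1u-D^2u\Big)^2d\psi=D\int_0^1(1-Du)^2\,\frac{(1+Du)^2}{Du}\,\frac{d\psi}u\le\frac92D^2\alpha^2\varepsilon .
\]
Both quantities in \eqref{linv} tend to $1-g$. Evaluating them on the crest line, with $\pi_0=1+g\alpha$, gives
\[
\int_0^1\frac fu\,d\psi=D,\qquad\int_0^1uf\,d\psi=1-\alpha-2g\alpha^2 .
\]
Therefore $\int_0^1f\,(1/u-D^2u)\,d\psi=D\alpha^2(3+2\varepsilon)$, and the Cauchy--Schwarz inequality yields
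\[
g^2\int_0^1f^2d\psi\ge\frac{(1-q^2)^2}{18}\cdot\frac{(3+2\varepsilon)^2}{\varepsilon}\ge\frac{\big[(1+q)\big(3+0.422(1-q)^2\big)\big]^2}{18\times0.211}.
\]
Here we used that $(3+2\varepsilon)^2/\varepsilon$ decreases on $(0,\frac32)$. The bracket increases with $q$ and exceeds $4.16$ at $q=0.3$. So the last expression exceeds $4.55$, which contradicts \eqref{low}.
\end{proof}

\section{Waves of Small Height}

Small long waves are approximated by the cnoidal waves of Korteweg and de Vries. We use this to prove uniqueness uniformly in the product $H\ell^2$.

\begin{theorem}[Small heights]\label{small}
There are $\delta>0$ and $\ell_1$ such that, for $\ell\ge\ell_1$, two Stokes waves of the same height $H\le\delta$ coincide. These waves have $q_0\ge\frac12$ and $g\le2$.
\end{theorem}

\begin{proof}
Consider pairs of distinct waves, indexed by $j=1,2$, with common $\ell\to\infty$ and common $H\to0$. By Proposition \ref{limit} and \eqref{crude}, $g\to1$ and $W\to1$ uniformly with all derivatives. This also proves the last assertion.

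\emph{Step 1: the equation.} Let $\eta$ be the elevation of the top above the trough, and $\langle\eta\rangle$ its mean. On the top, $z'=1-\langle\eta\rangle+\K\eta+i\eta'$ and $W=(q_1^2-2g\eta)\overline{z'}$. As $W$ is holomorphic and real on the bottom, $\Re W+\K(q_1^2\eta-g\eta^2)$ is constant. This is Babenko's equation \cite{Ba},
\[
(\K-1)\eta=F:=\beta\eta+\gamma B(\eta,\eta)+C,
\]
where $C$ is a constant, $\gamma=g/q_1^2\to1$, $\beta=\gamma(1-\langle\eta\rangle)-1\to0$, and
\[
B(\xi,\eta)=\tfrac12\big(\xi\K\eta+\eta\K\xi+\K(\xi\eta)\big).
\]
Thus $-\eta''=\mathcal JF$, where $\mathcal J$ has the symbol $k^2/(k\coth k-1)$. The symbols of $\K$ and $\mathcal J$ are smooth and of order one, with values $1$ and $3$ at the origin. Write $\|\cdot\|_m$ for the norm of $C^{m,1/2}(\R)$. With constants independent of $\ell$,
\begin{equation}\label{mult}
\|\mathcal JG\|_0\lesssim\|G\|_1,\qquad\|\mathcal JG-3G\|_0+\|\K G-G\|_0\lesssim\|G'\|_0 .
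\end{equation}

Since $F$ has mean zero, $\|\eta''\|_0\lesssim(|\beta|+\|\eta\|_2)\|\eta\|_2$. Also $\|\eta\|_2\lesssim H+\|\eta''\|_0$ and $\|\eta\|_2\to0$. With $\mu^2=|\beta_1|+|\beta_2|+H$, it follows that $\|\eta\|_2\lesssim H$, then that $\|\eta''\|_0+|C|\lesssim\mu^2H$, and by interpolation that $\|\eta'\|_1\lesssim\mu H$. Now \eqref{mult} gives, uniformly in $\phi$,
\[
\eta''+3\beta\eta+\tfrac92\eta^2+3C=o(\mu^2H).
\]

\emph{Step 2: the limit.} Put $\eta_j=Hv_j(\mu\phi)$, and let $h=\lim H/\mu^2$. Multiply the last equation by $v_j'$ and integrate from the trough. Since $v_j$ is monotone, we get $\frac12v_j'^2=\Pi_j(v_j)+o(1)$ for a polynomial $\Pi_j$ which vanishes at $0$ and $1$ and is nonnegative between them. Explicitly,
\[
\Pi_j(s)=\tfrac32s(1-s)(hs+e_j),\qquad e_j=h+\lim\beta_j/\mu^2\ge0 .
\]
The limit of $v_j$ is a nonincreasing solution of $v''=\Pi_j'(v)$ starting from rest at $1$. Therefore $\lim\mu\ell=\int_0^1ds/\sqrt{2\Pi_j}\in(0,\infty]$. This integral is strictly decreasing in $e_j$, so $e_1=e_2=e$, and the two limits are the same function $v$. The definition of $\mu$ gives $h+e>0$. If $e=0$, then $\mu\ell\to\infty$ and $v\to0$ at infinity.

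\emph{Step 3: the difference.} Let $\chi=\eta_1-\eta_2$ and
\[
M=\|\chi\|_\infty+|\beta_1-\beta_2|H/\mu^2+|C_1-C_2|/\mu^2>0 .
\]
We have $|\gamma_1-\gamma_2|\lesssim|\beta_1-\beta_2|+\|\chi\|_\infty$. Subtracting the two equations and arguing as in Step 1, we get $\|\chi''\|_0\lesssim\mu^2M$, $\|\chi'\|_1\lesssim\mu M$ and
\[
\chi''+3\beta_1\chi+\tfrac92(\eta_1+\eta_2)\chi+3(\beta_1-\beta_2)\eta_2+3(C_1-C_2)=o(\mu^2M).
\]
In the variable $\mu\phi$, the function $\chi/M$ therefore converges locally in $C^1$ to a bounded solution of
\[
\sigma''-\Pi''(v)\sigma=c_1v+c_2 .
\]
The heights being equal, $\chi$ and $\chi'$ vanish at the crest and at the trough. The Wronskian $\sigma'v'-\sigma v''$ has derivative $(c_1v+c_2)v'$ and vanishes at both ends. So $c_2=-c_1/2$, and the Wronskian equals $c_1v(v-1)/2$.

If $e>0$, then $\sigma/v'$ is monotone and tends to $0$ at both ends, which forces $c_1=0$. If $e=0$, any translates of $\chi/M$ going to infinity converge to the only bounded solution of $\sigma''-3h\sigma=c_2$ on $\R$, the constant $-c_2/3h$. Its value at the trough shows that $c_2=0$. In both cases $c_1=c_2=0$ and $\sigma=0$, and $\chi/M\to0$ uniformly. This contradicts the definition of $M$.
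\end{proof}

\section{The Global Curve}

We now prove Theorem \ref{main}. Take $\delta$ and $\ell_1$ from Theorem \ref{small}, and fix $\ell\ge\ell_0:=\max(4,\ell_1,\ell(\delta))$.

The right-hand side of \eqref{N} is a compact map, so the linearization of the equation in $(\theta,\nu)$ is Fredholm of index one. At a wave with $H\ge\delta$, the functional $\dot H$ is injective on its kernel by Theorem \ref{nondeg}. Hence the nearby solutions form a smooth curve parametrized by $H$. They are Stokes waves, because $\theta'(0)>0>\theta'(\ell)$ by part 1 of Lemma \ref{basic} and Hopf's lemma.

Moreover, the Stokes waves with $H\ge\delta$ and $\nu\le\nu_1$ form a compact set. Indeed \eqref{N} bounds them in $C^{1,1/2}$, and Lemma \ref{basic} gives $\nu>1$ and $\cos\theta\ge q_0/q_1\ge(8\nu_1)^{-1/3}$.

Start from any wave of height greater than $\delta$, and follow its curve in the direction of decreasing height. While $q_0\le0.1$, the parameter $\nu$ decreases, by Theorem \ref{nondeg}. While $q_0\ge0.1$, it is bounded in terms of $\delta$, by \eqref{crude}. So the curve stays in a compact set and can be followed down to the height $\delta$. Two waves of the same height lead in this way to the same wave of height $\delta$, by Theorem \ref{small}. By local uniqueness the two curves coincide. Together with Theorem \ref{small}, this shows that there is at most one wave of each height.

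By \cite{KN,AT} there is a connected set of Stokes waves which bifurcates from the flat surface and on which $\nu$ is unbounded. Since $\nu\le16$ when $H\le\delta$, it contains waves of all heights in $(0,\delta]$. By the above, the set of all heights is an open interval $(0,H_*)$, and $H_*\le2$ by \eqref{crude}.

If $H\to H_*$, then $\nu\to\infty$, since otherwise compactness would give a wave of height $H_*$. As $g$ is bounded, $q_0\to0$. Conversely $q_0$ is bounded below for $H\le H_1<H_*$, by Theorem \ref{small} and continuity along the curve. This completes the proof. \qed

\begin{remark}
Theorems \ref{cont} and \ref{energy} hold for every wavelength. The length of the wave is used to make the flow far from the crest uniform and supercritical, so that the terms on the right-hand boundary in \eqref{E1} and \eqref{E2} have a good sign. For shorter waves we do not know how to control these terms.
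\end{remark}

\end{document}
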